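# Sharp regularity of the law of the supremum of a Gaussian process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the distribution function of the supremum of a centered Gaussian process. We show that metric entropy alone forces $F$ to be smooth away from $0$, and we find the optimal amount of smoothness. If the entropy is $O(\varepsilon^{-p})$ with $p<2$, then $F\in C^\beta$ for every $\beta<1/p+1/2$, and this exponent is sharp. For every Hölder continuous field on a compact subset of $\mathbb R^d$, $F$ is $C^\infty$ and Gevrey of order $2$. This order is sharp even for fields with $C^\infty$ paths. No nondegeneracy is assumed. For smooth nondegenerate fields in any dimension, we also prove that the maximum has a $C^\infty$ density on the whole line, for any continuous mean and any compact parameter set.

## 1. Introduction

Let $(X_s)_{s\in T}$ be a separable Gaussian process, and put
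$$M=\sup_{s\in T}X_s,\qquad F(u)=\mathbb P(M\le u).$$
The function $F$ is explicit in only a few cases. How smooth is it?

### Previous results

*General processes.* Ylvisaker [21] and Tsirelson [18] proved the basic results. For a bounded process, $F$ is absolutely continuous to the right of the left endpoint of the support of $M$. The density there is continuous except for at most countably many downward jumps.

*Smooth nondegenerate fields.* Azaïs and Wschebor say that a Gaussian field satisfies $(H_k)$ if its paths are $C^k$ and its distinct partial derivatives of order at most $k$, at any finite set of distinct points, have a nondegenerate joint law. On an interval, $(H_{2k})$ implies $F\in C^k$ [2]. On a compact manifold of dimension $d>1$, they proved $F\in C^1$ under $C^2$ regularity and a weaker nondegeneracy condition [3]; see also [4]. They remark in [3] that one further derivative can be obtained, and that differentiating their formula runs into the singularities of certain "helix processes".

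*Special processes.* Malliavin calculus gives a $C^\infty$ density on $(0,\infty)$ for the Brownian sheet [8], fractional Brownian motion [13] and the linear stochastic heat equation [6].

*Maxima of $N$ variables.* Nazarov's inequality [16] bounds the density. Vijaykumar [19] obtained $F'(u)\le 4(\log N)/u$ for $u>0$ and any centered Gaussian vector. Bounds for derivatives of all orders are known when the smallest eigenvalue of the covariance is bounded below; see [12]. For arbitrary covariance, estimates of low order underlie the recent central limit theorems [5, 9, 15].

To my knowledge, no general theorem gave higher derivatives of $F$ without nondegeneracy assumptions, and infinite differentiability for $d>1$ was open even when $(H_k)$ holds for all $k$.

### New results

Let $N(\varepsilon)$ be the covering number of $T$ in the metric $\|X_s-X_{s'}\|_{L^2}$. Separability refers to this metric, so we may take $T$ countable. For noninteger $\beta$, $C^\beta$ denotes the local Hölder class. A function is *Gevrey of order $\sigma$* if locally $|f^{(k)}|\le C^{k+1}(k!)^\sigma$ for all $k$.

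**Theorem 1.** *Let $X$ be a centered separable Gaussian process.*

*(a) If $\log N(\varepsilon)=O(\varepsilon^{-p})$ for some $0<p<2$, then $F\in C^\beta(\mathbb R\setminus\{0\})$ for every $\beta<\frac1p+\frac12$.*

*(b) If $N(\varepsilon)=O(\varepsilon^{-D})$ for some $D$, then $F\in C^\infty(\mathbb R\setminus\{0\})$. Moreover, if $J$ is a compact subset of $\mathbb R\setminus\{0\}$ or $J=[1,\infty)$, there is $C$ such that*
$$\sup_J|F^{(k)}|\le C^k(k!)^2\qquad(k\ge1).$$

Part (b) covers every centered field with Hölder paths on a compact subset of $\mathbb R^d$ or of a manifold. It also covers Brownian bridges indexed by Vapnik–Chervonenkis classes. Both parts apply to $\sup|X_s|$, by doubling the index set. The level $0$ must be excluded, since the density of the maximum of Brownian motion jumps there.

**Theorem 2 (sharpness).**

*(a) For each $p\in(0,2)$ there is a centered Gaussian process with $\log N(\varepsilon)=O(\varepsilon^{-p})$ such that $F$ is not $C^\beta$ near $u=1$ for any $\beta>\frac1p+\frac12$.*

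*(b) There is a centered Gaussian process on $[0,1]$ with $C^\infty$ paths such that $F$ is not Gevrey of any order $\sigma<2$ near $u=1$. In particular, $F$ is not analytic there.*

We do not decide the endpoint $\beta=\frac1p+\frac12$.

Centering matters in Theorem 1. If $\xi$ is standard normal, the density of $\max(\xi,(\xi+1)/2)$ jumps at $1$. Under the hypotheses of [3, Theorem 3.1], however, we can remove both the centering and the restriction $u\ne0$.

**Theorem 3.** *Let $I$ be a compact smooth manifold of dimension $d$, with or without boundary. Let $Z$ be a centered Gaussian field on $I$ satisfying $(H_k)$ for every $k$. For every nonempty closed $T\subset I$ and every continuous $f:T\to\mathbb R$, the variable $\max_T(Z+f)$ has a $C^\infty$ density on $\mathbb R$ with bounded derivatives.*

The proof of Theorem 1 also gives a Nazarov-type inequality of every order.

**Theorem 4.** *Let $(X_1,\dots,X_N)$, $N\ge2$, be any centered Gaussian vector. Let $c_1,\dots,c_N\in\mathbb R$ and $G(u)=\mathbb P(X_i\le uc_i\text{ for all }i)$. Then $G\in C^\infty(0,\infty)$ and, with an absolute constant $C$,*
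$$|u^kG^{(k)}(u)|\le C^k\,k!\,(\log N+k)^k\qquad(u>0,\ k\ge1).$$
*For fixed $k$, the order $(\log N)^k$ is optimal.*

Finally, tail approximations can be differentiated any number of times.

**Corollary 5.** *In the setting of Theorem 1(b), let $\chi$ be smooth with bounded derivatives on $[1,\infty)$. Suppose that $R=1-F-\chi$ is $O(e^{-\kappa u^2})$ as $u\to\infty$, for some $\kappa>0$. Then $R^{(k)}(u)=O(e^{-\kappa'u^2})$ for all $k$ and all $\kappa'<\kappa$.*

For example, let $\chi(u)$ be the expected Euler characteristic of the excursion set of a smooth unit-variance field. Whenever the theorem of Taylor, Takemura and Adler [17] gives an error exponent $\kappa>1/2$, every derivative of $F$ is approximated with the same exponential rate. In that setting, this extends the density asymptotics of [3, Corollary 5.1] to all derivatives.

### Method and standard tools

In finite dimension, $F((1+t)u)$ is the Gaussian measure of a dilate $(1+t)K$ of a polyhedron. Differentiating the dilation directly produces factors that grow with the dimension. Instead, we write each point as $x+tz$, where $z\in K$ solves a penalized least squares problem. This gives a Steiner-type expansion with nonnegative terms. For typical points, $z$ has low Gaussian complexity, and positivity then bounds the expansion for complex $t$.

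The decomposition is modeled on mixed subdivisions of Minkowski sums (see [11]). Inequality (4) below is an analogue of the basic inequality of least squares regression. The passage from approximation rates to smoothness follows Bernstein's classical method.

Write $g$ for a standard Gaussian vector in $\mathbb R^n$, $\gamma$ for its law and $\varphi_n$ for its density. The *width* of a bounded set $A\subset\mathbb R^n$ is $w(A)=\mathbb E\sup_{a\in A}\langle a,g\rangle$. We use the following facts. See [14] for (G1), (G2) and other standard Gaussian theory.

**(G1) Dudley's theorem.** A subset of $T$ of diameter at most $2\varepsilon$ has expected supremum at most $C\int_0^\varepsilon\sqrt{\log N(x)}\,dx$. If this integral converges, the paths are bounded and uniformly continuous.

**(G2) Sudakov–Fernique inequality.** A $1$-Lipschitz map does not increase width.

**(G3) McMullen–Vitale bound for the Wills functional [20].** For bounded $A$,
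$$\mathbb E\exp\sup_{a\in A}\big(\langle a,g\rangle-\tfrac12|a|^2\big)\le e^{w(A)}.$$

**(D) Difference criterion [7, Chapters 2 and 6].** Let $f$ be continuous on an open interval, and let $\Delta_h^q$ be the $q$-th forward difference with step $h$. If $\Delta_h^qf=O(h^\beta)$ locally uniformly, where $0<\beta<q$ and $\beta$ is not an integer, then $f\in C^\beta$.

## 2. Holomorphic approximation

The following estimate is the core of the paper.

**Proposition 6.** *Let $X$ be a centered Gaussian process on a countable set $T$, let $(c_s)_{s\in T}$ be real numbers, and put*
$$G(t,\eta)=\mathbb P\big(X_s\le(1+t)c_s+\eta\ \text{ for all }s\in T\big).$$
*Let $L\ge1$ and $b>0$. Assume that $T$ is the union of at most $e^L$ nonempty sets $T_i$ with $\mathbb E\sup_{T_i}X\le b$, and that $\|X_s\|_{L^2}\le be^L$ for all $s$. Put $r=1/(600L)$.*

*Then for each integer $1\le m\le L$ there is a holomorphic function $\Psi$ on $\{|\zeta|<r\}$, real on the real axis, such that $|\Psi|\le12$ and*
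$$G(t,0)-14e^{-m}\le\Psi(t)\le G(t,mb/L)\qquad(0<t<r).\tag{1}$$

**Proof.** We may assume that $T$ is finite. Indeed, the hypotheses pass to subsets. Along finite sets increasing to $T$, the functions $G$ converge pointwise, and a subsequence of the functions $\Psi$ converges by Montel's theorem.

Write $X_s=\langle a_s,g\rangle$ with $a_s\in\mathbb R^n$, and let
$$K=\{x:\langle a_s,x\rangle\le c_s\text{ for all }s\}.$$
Then $G(t,0)=\gamma((1+t)K)$. If $K$ is empty, take $\Psi=0$. Otherwise let $\pi$ be the nearest-point projection onto $K$, and define
$$\Lambda=L/b,\qquad U(x)=\Lambda\max\Big(0,\ \max_s\big(\langle a_s,x\rangle-c_s\big)\Big).$$
The function $U$ is convex and nonnegative, and it vanishes on $K$. Its subdifferential $\partial U(x)$ is the convex hull of the gradients of the affine pieces active at $x$. Put
$$k(x)=\dim\partial U(x),\qquad \Gamma=\{(x,z):x\in\mathbb R^n,\ z\in\pi(\partial U(x))\},\qquad S_t(x,z)=x+tz.$$
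Note that $\Gamma$ does not depend on $t$.

*Step 1: a Steiner formula.* We claim that $S_t:\Gamma\to\mathbb R^n$ is a bijection for every $t>0$. We also claim that there is a positive measure $\mu$ on $\Gamma$, independent of $t$, such that
$$\gamma(S_tE)=\int_E t^{k(x)}\varphi_n(x+tz)\,d\mu(x,z)\qquad\text{for all Borel }E\subset\Gamma.\tag{2}$$

Fix $y\in\mathbb R^n$. The strongly convex function $z\mapsto\frac12|z|^2+U(y-tz)/t$ has a unique minimizer on $K$. A point $z\in K$ is this minimizer exactly when some $\nu\in\partial U(y-tz)$ satisfies
$$\langle\nu-z,z'-z\rangle\le0\qquad\text{for all }z'\in K.\tag{3}$$
Condition (3) says that $z=\pi(\nu)$. Hence exactly one $z$ has $(y-tz,z)\in\Gamma$, which proves bijectivity.

Partition $\mathbb R^n$ into finitely many cells according to the set of active pieces of $U$. On one cell $C$, the subdifferential is a fixed polytope $Q$, of dimension $k$ say. The active pieces agree on $C$, so $C$ lies in an affine subspace of dimension $n-k$.

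The point $\pi(\nu)$ is the orthogonal projection of $\nu$ onto the affine hull of the smallest face of $K$ containing $\pi(\nu)$. Since $K$ has finitely many faces, $\pi(Q)$ is covered by finitely many affine subspaces of dimension $k$.

Thus $\Gamma$ is a finite disjoint union of Borel pieces. On each piece $k(x)$ has a constant value $k$, and the piece lies in a product of affine subspaces of dimensions $n-k$ and $k$. On this product, $S_t$ is affine with absolute determinant $\delta t^k$, where $\delta\ge0$ does not depend on $t$. Define $\mu$ on the piece as $\delta$ times Lebesgue measure. Change of variables and the injectivity of $S_t$ on $\Gamma$ give (2). Pieces with $\delta=0$ have null images.

*Step 2: a basic inequality.* If $(x,z)\in\Gamma$ and $y=x+tz\in(1+t)K$, then
$$|z|^2+U(x)/t\le\langle y,z\rangle.\tag{4}$$
To prove this, write $z=\pi(\nu)$ with $\nu\in\partial U(x)$, and put $z'=y/(1+t)\in K$. Then $z'-x=t(z-z')$, so
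$$0=U(z')\ge U(x)+t\langle\nu,z-z'\rangle.$$
With (3), this gives $U(x)/t\le\langle\nu,z'-z\rangle\le\langle z,z'-z\rangle$. Hence the left side of (4) is at most $\langle y,z\rangle/(1+t)$. Since the left side is nonnegative, (4) follows.

*Step 3: the complexity of $z$.* Let $A=\{\Lambda\lambda a_s:0\le\lambda\le1,\ s\in T\}$, and let $A_k$ be the Minkowski sum of $k+1$ copies of $A$. By Carathéodory's theorem, $\partial U(x)\subset A_{k(x)}$.

Put $q=\lceil e^L\rceil$. The set $A$ is covered by the sets
$$\{\Lambda\lambda a_s:\ s\in T_i,\ j/q\le\lambda\le(j+1)/q\},\qquad 0\le j<q,$$
and there are at most $e^{3L}$ of them. Let $M_i=\max_{T_i}X$. For any $s\in T_i$,
$$\mathbb EM_i^+\le\mathbb EM_i+\mathbb EX_s^-\le b+be^L.$$
So each of these sets has width at most $\Lambda(b+q^{-1}\mathbb EM_i^+)\le3L$.

Width is additive under Minkowski sums, and $\pi$ is $1$-Lipschitz. By (G2), $\pi(A_k)$ is covered by at most $e^{3(k+1)L}$ sets of width at most $3(k+1)L$. Define
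$$\Theta_k(y)=\sup_{z\in\pi(A_k)}\big(\langle y,z\rangle-\tfrac12|z|^2\big).$$
Applying (G3) to each set of the cover gives $\mathbb Ee^{\Theta_k(g)}\le e^{6(k+1)L}$. By Markov's inequality, the set
$$\Omega=\{y:\Theta_k(y)\le7(k+1)L\text{ for all }k\ge0\}$$
satisfies $\gamma(\Omega^c)\le\sum_{k\ge0}e^{-(k+1)L}\le2e^{-L}$.

Put $R_k=14(k+1)L$ and $\tau=1/(28L)$, and let
$$E_k=\{(x,z)\in\Gamma:\ k(x)=k,\ |z|^2\le R_k,\ |\langle x,z\rangle|\le R_k,\ U(x)\le k+1\}.$$
We claim that
$$\Omega\cap(1+t)K\subset\bigcup_kS_tE_k\qquad(0<t\le\tau).\tag{5}$$
Take $y$ in the left side. Write $y=x+tz$ with $(x,z)\in\Gamma$, and let $k=k(x)$. Then $z\in\pi(A_k)$, so (4) and the definition of $\Omega$ give
$$|z|^2+U(x)/t\le\langle y,z\rangle\le\tfrac12|z|^2+\tfrac12R_k.$$
Hence $|z|^2\le\langle y,z\rangle\le R_k$ and $U(x)\le tR_k/2\le k+1$. Also $\langle x,z\rangle=\langle y,z\rangle-t|z|^2\in[0,R_k]$. This proves (5).

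*Step 4: complex $t$.* Define
$$\Psi_k(\zeta)=\zeta^k\int_{E_k}\exp\big(-\zeta\langle x,z\rangle-\tfrac12\zeta^2|z|^2\big)\,\varphi_n(x)\,d\mu.$$
By (2), $\Psi_k(t)=\gamma(S_tE_k)\le1$ for $t>0$. For $|\zeta|\le\tau$, the exponent has modulus at most $2\tau R_k=k+1$. Comparing the integrand with its value at $\zeta=\tau$ shows that $\Psi_k$ is holomorphic for $|\zeta|<\tau$, and that
$$|\Psi_k(\zeta)|\le e^{2(k+1)}(|\zeta|/\tau)^k\,\Psi_k(\tau).$$
Since $r/\tau<e^{-3}$, we obtain $|\Psi_k(\zeta)|\le e^{2-k}$ for $|\zeta|<r$.

Set $\Psi=\sum_{k<m}\Psi_k$. Then $|\Psi|\le e^2/(1-e^{-1})<12$. For $0<t<r$, (5) gives
$$G(t,0)\le2e^{-L}+\Psi(t)+12e^{-m},$$
which implies the lower bound in (1).

For the upper bound, let $(x,z)\in E_k$ with $k<m$. Since $z\in K$ and $U(x)\le m$,
$$\langle a_s,x+tz\rangle\le(1+t)c_s+m/\Lambda\qquad\text{for all }s.$$
The sets $S_tE_k$ are disjoint, so $\Psi(t)\le G(t,mb/L)$. ∎

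## 3. Proofs of Theorem 1, Theorem 4 and Corollary 5

For real $v\ne0$, let
$$D_{v,L}=\Big\{u\in\mathbb C:|u-v|<\frac{|v|}{2400L}\Big\}.$$
Put $u_0=v/(1+r/2)$. The map $u\mapsto u/u_0-1$ sends $D_{v,L}$ into the disc with diameter $(0,r)$. Apply Proposition 6 with $c_s\equiv u_0$. Whenever its hypotheses hold, we obtain a holomorphic $\Psi_{v,L}$ on $D_{v,L}$ with $|\Psi_{v,L}|\le12$ and
$$F(u)-14e^{-m}\le\Psi_{v,L}(u)\le F(u+mb/L)\qquad(u\in D_{v,L}\cap\mathbb R).\tag{6}$$

We also need a classical fact. Under the hypotheses of Theorem 1, $F$ is locally Lipschitz on $\mathbb R\setminus\{0\}$, and Lipschitz on $[\delta,\infty)$ for each $\delta>0$. Here is the argument.

By (G1), $X$ has a centered Gaussian law on a separable Banach space of uniformly continuous functions. Its support contains $0$, so $F>0$ on $(0,\infty)$. By Prékopa's theorem, $\log F$ is concave. Being also nondecreasing, $\log F$ is Lipschitz on $[\delta,\infty)$, and hence so is $F$. On $(-\infty,0)$, either $F$ vanishes identically or the variances of the $X_s$ are bounded away from $0$. In the second case $M$ has a locally bounded density, by the version of Ylvisaker's theorem in [3, Theorem 4.1].

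**Proof of Theorem 1(a).** Put $\alpha=\frac1p-\frac12$. For large $L$, cover $T$ by at most $e^L$ balls of radius $O(L^{-1/p})$. By (G1), Proposition 6 applies with $b=CL^{-\alpha}$. Take $m=\lceil(\alpha+1)\log L\rceil$. Then (6) and the Lipschitz property give
$$|F-\Psi_{v,L}|\le CL^{-\alpha-1}\log L\quad\text{on }D_{v,L}\cap\mathbb R,$$
uniformly for $v$ in a compact subset of $\mathbb R\setminus\{0\}$.

Fix $\theta\in(0,1)$ and an integer $q$ with $q(1-\theta)>\alpha+1$. For small $h>0$, take $L=h^{-\theta}$. Then $[v,v+qh]\subset D_{v,2L}$, and Cauchy's estimate gives $|\Psi_{v,L}^{(q)}|\le CL^q$ there. Therefore
$$|\Delta_h^qF(v)|\le Ch^{\theta(\alpha+1)}\log(1/h)+Ch^{q(1-\theta)}.$$
By (D), $F\in C^\beta$ for every $\beta<\theta(\alpha+1)$. Let $\theta\uparrow1$. ∎

**Lemma 7.** *Let $\theta>0$, let $L_0\ge1$ be an integer, and let $f$ be $C^\infty$ near $v\ne0$. Suppose that for every integer $L\ge L_0$ there is a holomorphic $\Psi_L$ on $D_{v,L}$ with $|\Psi_L|\le12$, and with $|f-\Psi_L|\le15e^{-\theta L}$ on $D_{v,L}\cap\mathbb R$. Then*
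$$|v^kf^{(k)}(v)|\le C_\theta^k\,k!\,(L_0+k)^k\qquad(k\ge1).$$

**Proof.** By scaling, take $v=1$. We first check that $\Psi_L^{(k)}(1)\to f^{(k)}(1)$. Let $h=L^{-k-2}$. The quotient $h^{-k}\Delta_h^k\Psi_L(1)$ differs from $\Psi_L^{(k)}(1)$ by $O(hL^{k+1})$. It differs from $h^{-k}\Delta_h^kf(1)$ by $O(h^{-k}e^{-\theta L})$. Both errors tend to $0$.

The function $\Psi_{2L}-\Psi_L$ is bounded by $30$ on $D_{1,2L}$, and by $30e^{-\theta L}$ on the real diameter. Apply the two-constants theorem in each half-disc. It gives the bound $30e^{-\omega\theta L}$ on $D_{1,4L}$, where $\omega>0$ is an absolute lower bound for the harmonic measure of the diameter. Cauchy's estimate and telescoping now give
$$|f^{(k)}(1)|\le C^kk!\Big(L_0^k+\sum_{L\in\{L_0,2L_0,4L_0,\dots\}}L^ke^{-\omega\theta L}\Big).$$
Since $L^ke^{-\omega\theta L/2}\le(2k/(\omega\theta))^k$, the sum is at most $(C_\theta k)^k$. ∎

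**Proof of Theorem 1(b).** Part (a) applies for every $p\in(0,2)$, so $F\in C^\infty(\mathbb R\setminus\{0\})$. We may assume $D\ge1$. For large integer $L$, cover $T$ by at most $e^L$ balls of radius $O(e^{-L/D})$. By (G1), the expected supremum on each ball is $O(\sqrt L\,e^{-L/D})$. So Proposition 6 applies with $b=e^{-L/(2D)}$ and $m=L$.

By (6) and the Lipschitz property, the hypothesis of Lemma 7 holds with $\theta=1/(3D)$ and a single $L_0$ for all $v\in J$. Finally, $(L_0+k)^k\le e^{L_0+k}k!$. ∎

**Proof of Theorem 4.** A coordinate of variance zero either imposes no constraint or makes $G$ vanish on $(0,\infty)$. After rescaling the other coordinates and their $c_i$, we may assume that all variances equal $1$.

For $v>0$ and integer $L\ge L_0=\lceil2\log N\rceil$, apply Proposition 6 with thresholds $u_0c_i$, the cover by singletons, $b=e^{-L}$ and $m=L$. Raising every threshold by $\eta$ changes the probability by at most $N\eta$. Thus $G$ is approximated on $D_{v,L}\cap\mathbb R$ with error at most
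$$(14+N)e^{-L}\le15e^{-L/2}.$$
The difference argument used for Theorem 1(a) shows that $G$ is smooth. Lemma 7 then gives the bound.

For optimality, take independent standard normal coordinates and $c_i=a$, where $1-\Phi(a)=1/N$ and $\Phi$ is the standard normal distribution function. Then $a^2\sim2\log N$ and $G(1+x/a^2)\to\exp(-e^{-x})$. The limit has a nonzero $k$-th difference. By the mean value theorem, $|G^{(k)}(u)|$ is at least of order $(\log N)^k$ at some $u=1+O(1/\log N)$. ∎

**Proof of Corollary 5.** By Theorem 1(b), all derivatives of $R$ are bounded on $[1,\infty)$. Apply the Landau–Kolmogorov inequality
$$\|R^{(k)}\|_\infty\le C_{k,q}\|R\|_\infty^{1-k/q}\|R^{(q)}\|_\infty^{k/q}$$
on the half-line $[u,\infty)$, with $q$ so large that $\kappa(1-k/q)>\kappa'$. ∎

## 4. Proof of Theorem 2

The examples place a sequence of small, slightly smoothed corners in the graph of $F$ at $u=1$.

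**Construction.** In case (a), put $\alpha=\frac1p-\frac12$ and $\kappa(L)=L^{-\alpha}$. In case (b), put $\kappa(L)=e^{-L\log L}$. We will choose large integers $N_j$ with $N_{j+1}\ge2N_j$. Define
$$1-\Phi(a_j)=1/N_j,\qquad L_j=a_j^2,\qquad\kappa_j=\kappa(L_j).$$
For large $N_j$ we have $N_j\le e^{L_j}$ and $\kappa_j\le1$. Let $\xi$ and the $\xi_{j,i}$ be independent standard normal variables, and put
$$Y_{j,i}=\frac{\xi+\kappa_j\xi_{j,i}/a_j}{1+\kappa_j}\quad(j\ge1,\ 1\le i\le N_j),\qquad M=\max\Big(\xi,\ \sup_{j,i}Y_{j,i}\Big).$$

In case (a), the process consists of $\xi$ and the $Y_{j,i}$. In $L^2$, block $j$ lies within $\kappa_j/a_j=L_j^{-1/p}$ of the segment $\{\lambda\xi:0\le\lambda\le1\}$. So $\xi$ and the blocks with $L_j^{-1/p}\le\varepsilon$ are covered by $O(1/\varepsilon)$ sets of diameter at most $3\varepsilon$. The other blocks contain at most $2\exp(\varepsilon^{-p})$ variables in total. Hence $\log N(\varepsilon)=O(\varepsilon^{-p})$.

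In case (b), divide $[2^{-j},2^{-j+1}]$ into $N_j$ equal intervals. Inside the $i$-th, place a rescaled copy $\psi_{j,i}$ of a fixed smooth nonnegative bump with maximum $1$. Set
$$X(t)=\xi+\sum_{j,i}\psi_{j,i}(t)(Y_{j,i}-\xi),\qquad t\in[0,1].$$
We have $\mathbb E\max_i|Y_{j,i}-\xi|=O(\kappa_j)$, and $\sum_j\kappa_j(2^jN_j)^k<\infty$ for every $k$. So the series converges almost surely in every $C^k[0,1]$. Clearly $\max X=M$.

**The distribution function near $1$.** Let $F_j$ be the distribution function of the maximum of $\xi$ and the first $j$ blocks. Put
$$H_j(w)=\Phi(a_jw)^{N_j},\qquad g_j(u,v)=\varphi_1(u-v)\prod_{i<j}H_i(u+v/\kappa_i).$$
Conditioning on $\xi=u-v$ and substituting $v=\kappa_j(w-u)$ gives
$$F_j(u)=\kappa_j\int_u^\infty g_j\big(u,\kappa_j(w-u)\big)H_j(w)\,dw.$$
Let $\widetilde F_j(u)$ be the same expression with lower limit $0$ in place of $u$.

Below, $B_j$ denotes constants that depend only on $N_1,\dots,N_{j-1}$. The function $g_j$ depends only on these integers. It is entire and takes values in $(0,1)$ on $\mathbb R^2$. Since $\Phi$ is bounded on horizontal strips,
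$$|g_j(u,v)|\le B_je^{-(\operatorname{Re}v)^2/4}\qquad(|u|\le2,\ |\operatorname{Im}v|\le1).$$
Hence $\widetilde F_j$ is holomorphic and bounded by a constant $B_j$ on $\{|u-1|<1\}$.

Write $L=L_j$ and $\ell=4(\log L)/L$, which we may assume is at most $1/4$. For $\delta\ge0$ we have $1-\Phi(a-\delta)\ge e^{a\delta-\delta^2/2}(1-\Phi(a))$. Taking $a=a_j$ and $\delta=a_j\ell$ gives $H_j(1-\ell)\le e^{-L^2}$. Also $H_j(1)=(1-1/N_j)^{N_j}\ge1/4$. Therefore, after enlarging $B_j$,
$$0\le\widetilde F_j-F_j\le e^{-L^2}\ \text{ on }[0,1-\ell],\qquad(\widetilde F_j-F_j)(1+\ell)\ge\kappa_j\ell/B_j.\tag{7}$$

For $u\ge0$, a union bound over the later blocks gives
$$0\le F_j(u)-F(u)\le\sum_{i>j}\frac{\kappa_i}{\sqrt{2\pi}}\int_0^\infty(1-H_i(w))\,dw\le\sum_{i>j}\kappa_i,\tag{8}$$
because each integral is at most $\sqrt{2\log(N_i+1)}/a_i\le2$. Now choose the $N_j$ recursively, growing so fast that
$$B_j\le\log L_j,\qquad\sum_{i>j}\kappa_i\le e^{-L_j^2}\qquad\text{for all }j.$$

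**Polynomial approximation.** Let $e_q$ be the uniform distance on $[1-2\ell,1+\ell]$ from $F$ to the polynomials of degree less than $q$. By Taylor expansion of $\widetilde F_j$ at $1$, the function $\widetilde F_j-F$ is within $e_q+2B_j(2\ell)^q$ of such a polynomial $P$ on this interval. Chebyshev's extremal inequality gives
$$|P(1+\ell)|\le10^{q-1}\max_{[1-2\ell,\,1-\ell]}|P|.$$
Combining this with (7) and (8), we obtain, for all $j$ and all $q\ge1$,
$$\frac{4\kappa(L)}L\le10^q\Big(e_q+2(2\ell)^q\log L+2e^{-L^2}\Big).\tag{9}$$

In case (a), suppose that $F\in C^\beta$ near $1$ with $\beta>\alpha+1$. We may assume that $\beta$ is not an integer. Take $q=\lceil\beta\rceil$, so that $e_q=O(\ell^\beta)$. As $j\to\infty$, the right side of (9) is $o(L^{-\alpha-1})$, while the left side is $4L^{-\alpha-1}$. This is a contradiction.

In case (b), suppose that $F$ is Gevrey of order $\sigma$ near $1$, where we may assume $1\le\sigma<2$. Taylor's theorem gives $e_q\le C(2Cq^{\sigma-1}\ell)^q$. Take $q=\lceil L\log L\rceil$. For large $j$, the right side of (9) is at most $\exp(-cL\log^2L)$ with $c>0$. The left side is $4L^{-1}\exp(-L\log L)$. This is again a contradiction. ∎

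## 5. Proof of Theorem 3

A general mean destroys the dilation structure, so we use translations instead. The near-maximizers form boundedly many small clusters with high probability. On these clusters, a Cameron–Martin function of bounded norm is almost constant.

Fix a Riemannian distance on $I$. Let $H$ be the Cameron–Martin space of $Z$. It embeds continuously in every $C^k(I)$. By $(H_k)$, finitely many partial derivatives of an element of $H$ at distinct points can be prescribed arbitrarily.

The first lemma makes this uniform when points collide. Interpolation is used in a similar way by Gass and Stecconi [10].

**Lemma 8.** *Given $n,q\ge1$, there are a finite-dimensional subspace $H_0\subset H$ and constants $Q,C$ with the following property. For all $t_1,\dots,t_n\in I$ and $\psi\in C^\infty(I)$, there is $h\in H_0$ with $\|h\|_H\le C\|\psi\|_{C^Q}$ whose derivatives of order less than $q$ agree with those of $\psi$ at every $t_i$.*

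**Proof.** By compactness of $I^n$, it suffices to treat configurations $\mathbf t$ near a fixed configuration $\mathbf s$. We then add the finitely many resulting subspaces.

Choose disjoint coordinate boxes around the distinct points of $\mathbf s$. Consider a box containing $n'$ of the points $t_i$. In each coordinate, take the Hermite interpolation operator whose nodes are the corresponding coordinates of these $n'$ points, each repeated $q$ times. The tensor product of these operators maps into the polynomials of degree less than $n'q$ in each variable. It preserves all derivatives of order less than $q$ at the $n'$ points.

Let $\Pi_{\mathbf t}$ be the direct sum of these tensor products over the boxes, and put $Q=dnq$. By Newton's formula and the Hermite–Genocchi integral for divided differences, $\Pi_{\mathbf t}$ is bounded on $C^Q$ uniformly in $\mathbf t$, and $\Pi_{\mathbf t}\psi$ is continuous in $\mathbf t$.

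The operator $\Pi_{\mathbf s}$ records finitely many Taylor coefficients at distinct points. So it maps some finite-dimensional $H_0\subset H$ bijectively onto its target space. For $\mathbf t$ near $\mathbf s$, the restriction $\Pi_{\mathbf t}|_{H_0}$ remains invertible, with uniformly bounded inverse. Take $h=(\Pi_{\mathbf t}|_{H_0})^{-1}\Pi_{\mathbf t}\psi$. ∎

The next lemma quantifies the fact that a convex function rarely has a high-dimensional subdifferential. Its proof uses Minty's parametrization, as in [1].

**Lemma 9.** *For every $n\ge1$ there are $\eta,C>0$ such that the following holds for all $\rho\in[\frac12,1]$ and $\varepsilon\in(0,1)$. Let $Y=f+\rho Z$ and*
$$S=\{t\in T:Y(t)\ge\max\nolimits_TY-\varepsilon\}.$$
*The probability that $S$ contains $n+1$ points at mutual distances at least $\varepsilon^\eta$ is at most $C\varepsilon^{n/4}$.*

**Proof.** Take $H_0$ and $Q$ from Lemma 8 for $n+1$ points and $q=1$. Put $\eta=1/(4Q)$. Let $h_1,\dots,h_D$ be an orthonormal basis of $H_0$, and write
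$$Y(t)=\langle\xi,v(t)\rangle+Y^\perp(t),\qquad v=\rho(h_1,\dots,h_D),$$
where $\xi$ is standard Gaussian in $\mathbb R^D$ and independent of $Y^\perp$. Condition on $Y^\perp$. None of the constants below depend on it. The function
$$V(x)=\max_{t\in T}\big(\langle x,v(t)\rangle+Y^\perp(t)\big)$$
is convex. Call $x\in\mathbb R^D$ *bad* if the event in the lemma occurs when $\xi=x$.

Let $x$ be bad, with corresponding points $t_0,\dots,t_n$. Apply Lemma 8 to bump functions of radius comparable to $\varepsilon^\eta$. This gives vectors $w_j$ with
$$\langle w_j,v(t_i)\rangle=\delta_{ij},\qquad|w_j|\le C\varepsilon^{-1/4}.$$
Each $v(t_j)$ is therefore at distance at least $c\varepsilon^{1/4}$ from the affine hull of the others. So the simplex $\Sigma_x=\operatorname{conv}\{v(t_0),\dots,v(t_n)\}$ has $n$-dimensional volume at least $c\varepsilon^{n/4}$. Since the $t_i$ lie in $S$, every $a\in\Sigma_x$ satisfies
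$$V(x')\ge V(x)-\varepsilon+\langle a,x'-x\rangle\qquad\text{for all }x'.\tag{10}$$

Let $P(y)$ be the minimizer of $V(\cdot)+\frac12|\cdot-y|^2$. This proximal map is $1$-Lipschitz, and $y-P(y)\in\partial V(P(y))$. For $a\in\Sigma_x$ and $x'=P(x+a)$, we thus have
$$V(x)\ge V(x')+\langle x+a-x',x-x'\rangle.$$
Adding (10) gives $|x'-x|^2\le\varepsilon$. Let $W_x$ be the $\sqrt\varepsilon$-neighborhood of $x+\Sigma_x$. Then
$$P(W_x)\subset\overline B(x,2\sqrt\varepsilon),\qquad\operatorname{vol}(W_x)\ge c\,\varepsilon^{n/4+(D-n)/2}.$$

In any unit cube, take a maximal $5\sqrt\varepsilon$-separated family of bad points. Their sets $W_x$ are disjoint, because their images under $P$ are disjoint. They lie in a ball of fixed radius, because $v$ is bounded. So the family has at most $C\varepsilon^{-n/4-(D-n)/2}$ members.

The balls of radius $5\sqrt\varepsilon$ around these points cover the bad set in the cube. Its volume is therefore at most $C\varepsilon^{n/4}$. Summing over lattice cubes against the Gaussian density proves the lemma. ∎

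**Proof of Theorem 3.** Let $M=\max_T(Z+f)$. Fix $n,q\ge1$. For large $\lambda>0$, put
$$\varepsilon=\lambda^{-1/4},\qquad\delta=\lambda^{-1/2},\qquad\rho=\sqrt{1-\delta^2}.$$
Realize $Z$ as $\rho Z_1+\delta Z_2$, with $Z_1,Z_2$ independent copies of $Z$. Let $Y=f+\rho Z_1$, and let $S$ be as in Lemma 9. Outside an event of probability $C\varepsilon^{n/4}$, the set $S$ is covered by balls of radius $\varepsilon^\eta$ around $n$ points $t_1,\dots,t_n$. Condition on a value of $Z_1$ for which this holds.

Apply Lemma 8 to these points and $\psi\equiv1$. With Taylor's theorem, we get $h\in H$ such that
$$c\le\|h\|_H\le C,\qquad\sup_S|h-1|\le C\varepsilon^{\eta q}.$$
The lower bound on the norm follows from $h(t_1)=1$. Write $Z_2=\xi h/\|h\|_H+Z_3$, where $\xi$ is standard normal and independent of $Z_3$. Define
$$M'=\frac{\delta\xi}{\|h\|_H}+\max_S(Y+\delta Z_3).$$
The two terms are conditionally independent, so
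$$\big|\mathbb E[e^{i\lambda M'}\mid Z_1]\big|\le\exp\Big(-\frac{\lambda^2\delta^2}{2\|h\|_H^2}\Big)\le e^{-c\lambda}.$$

By Fernique's theorem, $2\delta\|Z_2\|_\infty\le\varepsilon$ outside an event of probability $Ce^{-c\sqrt\lambda}$. When this inequality holds, the maximum of $Y+\delta Z_2$ over $T$ is attained in $S$. Hence $|M-M'|\le C|\xi|\varepsilon^{\eta q}$. Combining these estimates and averaging over $Z_1$ gives
$$|\mathbb Ee^{i\lambda M}|\le C\big(\lambda^{-n/16}+\lambda^{1-\eta q/4}+e^{-c\sqrt\lambda}\big).$$

Choose $n$ large, which fixes $\eta$, and then choose $q$ large. The characteristic function of $M$ thus decays faster than every power. Fourier inversion gives a $C^\infty$ density with bounded derivatives. ∎
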